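# Dense subgroups of index two in anisotropic groups

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* Primary 20G15; Secondary 14C25, 19C09.

*Key words and phrases.* Margulis–Platonov conjecture, congruence subgroup problem, anisotropic group, zero-cycle.

> ABSTRACT. We define a degree modulo 2 for points of an anisotropic group over a field of rational functions in three variables. It is a homomorphism with dense kernel. Hence the Margulis–Platonov description of normal subgroups fails over finitely generated fields, in every Dynkin type.

## Introduction

The Margulis–Platonov conjecture describes the normal subgroups of $G(K)$, for an absolutely almost simple, simply connected group $G$ over a global field $K$. It says that a non-central one is open in the topology given by the finite places at which $G$ is anisotropic (cf [PR, Chapter 9], [Se], [SS]). The following question, associated with Prasad and with Rapinchuk and Segev [RS], asks how much of this survives over other fields.

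*Let $K$ be an infinite finitely generated field. Is every normal subgroup of finite index in $G(K)$ open in the topology defined by finitely many height one valuations of $K$?*

Earlier work deals with division algebras $D$ and points in the positive direction. A normal subgroup $N$ of finite index in $D^*$ is open for some valuation if the commuting graph of $D^*/N$ has diameter at least 4 [RS]. An extension of this result shows that all finite quotients of $D^*$ are solvable [RSS]. Criteria involving several valuations are studied in [ERS].

We show that the answer is negative in every Dynkin type. This includes $G_2$, $F_4$ and $E_8$, whose groups of points over number fields are simple. Specifically:

- we construct a homomorphism $\delta\colon G(K)\to\mathbf Z/2$ for function fields $K/k$ of transcendence degree 3, whenever the $k$-group $G$ stays anisotropic over all extensions of odd degree (see Theorem 3.2);
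- we prove that $\ker\delta$ is a dense subgroup of index 2 if $K=k(x,y,z)$ and $G$ splits over a quadratic extension, and we obtain dense normal subgroups of every index $2^m$ from one more variable (see Theorems 4.1, 4.2);
- we show that congruence conditions imposed simultaneously at all anisotropic valuations of $k(x,y,z)/k$ do not force $\delta$ to vanish either (see Theorem 4.3);
- we give examples of every type over $\mathbf Q(x,y,z)$, and over rational function fields in every characteristic other than 2 (see Theorem 5.3).

The topological prototype of $\delta$ is the degree of a map from a closed 3-manifold to $SU(2)$, which is additive under pointwise multiplication. Counting points modulo those of even degree is familiar from Rost's degree formula [Me] and from Vishik's isotropic Chow groups [Vi]. For norm one groups of division algebras, the Chow groups that we need were studied in [Sh] and [KM].

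We fix a field $k$ with $\operatorname{char}k\ne2$ and an absolutely almost simple, simply connected $k$-group $G$.

## 1. Points of odd degree.

Let $\mathcal P$ be the variety of proper parabolic subgroups of $G$. It is projective, and for a field $L\supseteq k$ the group $G_L$ is isotropic if and only if $\mathcal P(L)\ne\emptyset$.

**Definition 1.1.** A $k$-scheme of finite type is *even* if all its closed points have even degree over $k$. The group $G$ is *2-anisotropic* if $\mathcal P$ is even, that is, if $G$ is anisotropic over every finite extension of odd degree.

Groups over finite fields are quasi-split, so a 2-anisotropic group can exist only if $k$ is infinite.

Let $Y$ be a projective $k$-variety, and let $U\subseteq Y$ be open with even complement. The sequence $CH_0(Y\setminus U)\to CH_0(Y)\to CH_0(U)\to0$ is exact. Therefore the parity of the degree of a zero-cycle gives a homomorphism
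$$\deg_2\colon CH_0(U)\to\mathbf Z/2.\tag{1.1}$$

**Lemma 1.2.** *If $G$ is 2-anisotropic over $k$, then it is 2-anisotropic over $k(s)$.*

Proof. As $\mathcal P$ is projective, a closed point of odd degree on $\mathcal P_{k(s)}$ specializes, at $s=0$, to a zero-cycle of odd degree on $\mathcal P$. ⋄

**Lemma 1.3.** *If $G$ is 2-anisotropic, then it is an open subset of a projective variety $\overline G$ such that $\overline G\setminus G$ is even.*

Proof. Embed $G$ as a closed subgroup of some $SL(V)$. Let $\overline G$ be the closure of $\{[g:1]\mid g\in G\}$ in $\mathbf P(\operatorname{End}V\oplus k)$. Since $G$ is closed in $\operatorname{End}V$, a closed point of $\overline G\setminus G$ with residue field $L$ has the form $[A:0]$, where $0\ne A\in\operatorname{End}V\otimes L$.

Let $G$ act on $\operatorname{End}V$ by left multiplication. Let $\phi$ be an invariant homogeneous polynomial of degree $d>0$. It is constant on $G$, so the equation $\phi(X)=\phi(1)t^d$ holds at all points $[X:t]$ of $\overline G$. Hence $\phi(A)=0$. It follows that $0$ lies in the closure of the orbit of $A$.

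By Kempf's theorem [Ke, Corollary 4.3], there is a cocharacter $\lambda$ of $G$, defined over the perfect closure of $L$, with $\lim_{s\to0}\lambda(s)A=0$. It is non-trivial because $A\neq0$. Thus $G$ is isotropic over a finite purely inseparable extension $L'/L$. The degree $[L':k]$ is even and $[L':L]$ is odd, so $[L:k]$ is even. ⋄

In particular, $\deg_2$ is defined on $CH_0(G)$. Our computations will take place in a three-dimensional subgroup, supplied by the following standard argument.

**Lemma 1.4.** *Suppose that $G$ is anisotropic and splits over a quadratic extension $L/k$. Then $G$ has a $k$-subgroup $S\simeq SL_1(D)$, with $D$ a quaternion division algebra, such that $S_L$ is the subgroup $SL_2$ attached to a long root.*

Proof. Denote the conjugation of $L/k$ by a bar. The variety of Borel subgroups of $G_L$ is $L$-rational, so its Weil restriction is $k$-rational. Since $k$ is infinite, we can choose a Borel subgroup $B\subset G_L$ opposite to $\overline B$.

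The maximal torus $B\cap\overline B$ is defined over $k$ and split over $L$. The conjugation exchanges its positive and negative roots, so it sends the highest root $\alpha$ to $-\alpha$. The subgroup generated by the root groups of $\pm\alpha$ therefore descends to a $k$-subgroup $S$. It is a form of $SL_2$, because $G$ is simply connected, and it is anisotropic. ⋄

## 2. $H^1(G,\mathcal K_2)$ and $CH^3(G)$.

In this section we produce a cycle class of codimension 3 on $G$ that is additive with respect to the group law. We use three known results. Cohomology is taken in the Zariski topology.

**(a)** For a smooth $k$-variety $X$ there is a spectral sequence
$$E_2^{p,q}=H^p(X,\mathcal K_{-q})\ \Rightarrow\ K_{-p-q}(X),\tag{2.1}$$
and there is an isomorphism $H^p(X,\mathcal K_p)\simeq CH^p(X)$. Both are compatible with pull-backs along morphisms of smooth varieties ([BG], [Qu], [Gi]). In particular, we have a natural homomorphism
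$$d_2\colon H^1(X,\mathcal K_2)\to CH^3(X).\tag{2.2}$$

**(b)** Let $H$ be a simply connected semisimple $k$-group. Then $H^1(H,\mathcal K_2)$ is the group of integral quadratic forms on the cocharacter lattice of a maximal torus that are invariant under the Weyl group and the Galois group. This identification is compatible with group homomorphisms ([EKLV], [GMS, Part II, §§6–7]; see also [BD]).

Hence $H^1(G,\mathcal K_2)$ is infinite cyclic. Its generator $\xi_G$ is the form with value 1 on the coroots of long roots. Moreover, $H^1(G\times G,\mathcal K_2)$ has basis $p_1^*\xi_G$, $p_2^*\xi_G$, where $p_1,p_2$ are the projections.

**(c)** For a quaternion algebra $D$, the rank map $K_0(SL_1(D))\to\mathbf Z$ is an isomorphism. This follows from Swan's computation for affine quadrics [Sw]. It holds for all simply connected semisimple groups [Pa].

We put
$$\sigma_G=d_2(\xi_G)\in CH^3(G).\tag{2.3}$$

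Let $m\colon G\times G\to G$ be the multiplication. By (b), $m^*\xi_G=a\,p_1^*\xi_G+b\,p_2^*\xi_G$ for some integers $a,b$. Restricting to $G\times1$ and to $1\times G$ we find $a=b=1$. Also by (b), the class $\xi_G$ restricts to $\xi_S$ on the subgroup $S$ of Lemma 1.4. The naturality of (2.2) now gives the following.

**Proposition 2.1.** *We have $m^*\sigma_G=p_1^*\sigma_G+p_2^*\sigma_G$. If $S\subseteq G$ is as in Lemma 1.4, then $\sigma_G|_S=\sigma_S$.*

A quaternion division algebra does not split over an extension of odd degree, so $S$ is 2-anisotropic. It has dimension 3, so $\sigma_S$ is the class of a zero-cycle.

**Proposition 2.2.** *Let $S=SL_1(D)$, where $D$ is a quaternion division algebra. Then $\deg_2\sigma_S=1$.*

Proof. Consider the term $E_2^{3,-3}=CH_0(S)$ of (2.1). No non-zero differential leaves it, since $\dim S=3$. The term $E_\infty^{3,-3}$ is a subgroup of the kernel of the rank map, so it vanishes by (c).

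Only two differentials arrive at this position: $d_2$ from $H^1(S,\mathcal K_2)$, and $d_3$ from a subgroup of $H^0(S,\mathcal K_1)=\mathcal O(S)^*$. The second one is zero, because every unit lifts to $K_1(S)$. Hence $d_2$ is onto, and $\sigma_S$ generates $CH_0(S)$. Finally, $\deg_2$ is non-zero on $CH_0(S)$, as $S$ has a rational point. ⋄

## 3. The degree.

In this section $G$ is 2-anisotropic, and $K/k$ is a finitely generated extension of transcendence degree 3. An element of $G(K)$ is a rational map from a threefold to $G$. We want to count the points in the preimage of $\sigma_G$.

A *model* of $f\in G(K)$ is a pair $(Y,U)$ such that:

1. $Y$ is an integral projective $k$-variety with function field $K$;
2. $U\subseteq Y$ is a non-empty open subset with even complement;
3. $f$ extends to a morphism $U\to G$.

We allow $U$ to be singular. Since $G$ is smooth, the cap product $f^*\sigma_G\cap[U]\in CH_0(U)$ is still defined. It is functorial, it commutes with restriction to open subsets, and it satisfies the projection formula [Fu, §8.1 and Chapter 17]. We put
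$$\delta(f)=\deg_2\bigl(f^*\sigma_G\cap[U]\bigr)\in\mathbf Z/2.\tag{3.1}$$

**Lemma 3.1.** *Any finitely many elements of $G(K)$ have a common model. The value (3.1) does not depend on the model.*

Proof. Let $f_1,\dots,f_n\in G(K)$, and let $Y_0$ be a projective variety with function field $K$. Take $\overline G$ from Lemma 1.3. Let $Y$ be the closure of the graph of $(f_1,\dots,f_n)$ in $Y_0\times\overline G^{\,n}$, and put $U=Y\cap(Y_0\times G^n)$. Every closed point of $Y\setminus U$ is mapped to $\overline G\setminus G$ by one of the projections, so it has even degree. Thus $(Y,U)$ is a common model.

Two operations on models preserve (3.1). First, we may shrink $U$, keeping the complement even. This removes from a zero-cycle only points of even degree.

Second, we may replace $(Y,U)$ by $(Y',U')$, where $\pi\colon Y'\to Y$ is a projective birational morphism and $U'=\pi^{-1}U$. Indeed, $Y'\setminus U'$ is even, proper push-forward preserves degrees, and
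$$\pi_*\bigl((f\pi)^*\sigma_G\cap[U']\bigr)=f^*\sigma_G\cap[U].\tag{3.2}$$

Given two models $(Y_1,U_1)$ and $(Y_2,U_2)$, let $Y'$ be the closure of the diagonal image of $\operatorname{Spec}K$ in $Y_1\times Y_2$. Let $U'$ be the intersection of the preimages of $U_1$ and $U_2$. The model $(Y',U')$ is obtained from each of the given ones by the two operations. ⋄

**Theorem 3.2.** *The map $\delta\colon G(K)\to\mathbf Z/2$ is a homomorphism.*

Proof. Let $(Y,U)$ be a common model of $f$ and $g$. It is also a model of $fg=m\circ(f,g)$. By Proposition 2.1,
$$(fg)^*\sigma_G\cap[U]=(f,g)^*(p_1^*\sigma_G+p_2^*\sigma_G)\cap[U]=f^*\sigma_G\cap[U]+g^*\sigma_G\cap[U].\tag{3.3}$$
Now apply $\deg_2$. ⋄

On the subgroup $S$ this homomorphism is easy to evaluate. For $f\in S(K)$, let $k(f)\subseteq K$ be the subfield generated by the coordinates of $f$. Put $d(f)=[K:k(f)]$ if this degree is finite, and $d(f)=0$ otherwise.

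**Proposition 3.3.** *Let $S\subseteq G$ be as in Lemma 1.4. Then $\delta(f)=d(f)\bmod 2$ for all $f\in S(K)$.*

Proof. Let $Y$ be the closure of the graph of $f$ in $Y_0\times\overline S$, and let $U=Y\cap(Y_0\times S)$. Then $(Y,U)$ is a model of $f$. The morphism $f\colon U\to S$ is proper, and $f_*[U]=d(f)[S]$. Proposition 2.1 and the projection formula give
$$f_*\bigl(f^*\sigma_G\cap[U]\bigr)=\sigma_S\cap f_*[U]=d(f)\,\sigma_S.\tag{3.4}$$
The claim follows from Proposition 2.2. ⋄

## 4. Dense subgroups of finite index.

In this section $G$ is 2-anisotropic and splits over a quadratic extension of $k$. By Lemma 1.2, both assumptions persist when variables are adjoined to $k$.

For a field $K\supseteq k$, the *congruence topology* on $G(K)$ is the topology induced by the diagonal embedding in $\prod_vG(K_v)$. Here $v$ runs over all non-trivial absolute values of $K$, archimedean or not. A subgroup that is open for a finite set of height one valuations is open in this topology, hence closed. So a proper dense subgroup is not open for any such set.

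We first write down some elements of $S(K)$. Let $1,i,j,ij$ be a standard basis of $D$, and let $N$ be the reduced norm. The algebra $D$ remains a division algebra over $k(x,y,z)$. Put
$$E=k(x/z,\,y/z),\qquad w=\frac xz\,i+\frac yz\,j+ij,\tag{4.1}$$
so that $k(x,y,z)=E(z)$. For $t\in E(z)^*$ define
$$g(t)=(1+tw)(1-tw)^{-1}\in S(E(z)).\tag{4.2}$$
We have $tw=(g(t)-1)(g(t)+1)^{-1}$, and therefore
$$k(g(t))=E(t).\tag{4.3}$$

Let $\deg t$ be the degree of $t$ as a rational function of $z$ over $E$, that is, the degree of its polar divisor on $\mathbf P^1_E$. If $K$ is an extension of $k(x,y,z)$ of odd degree, then (4.3) and Proposition 3.3 give
$$\delta(g(t))=\deg t\bmod 2.\tag{4.4}$$

**Theorem 4.1.** *Let $K$ be an extension of odd degree of $k(x_1,\dots,x_n)$, where $n\ge3$. Then $G(K)$ has a subgroup of index 2 that is dense in the congruence topology.*

Proof. Adjoining $n-3$ of the variables to $k$, we may assume that $K$ has odd degree over $k(x,y,z)$. We shall show that $\ker\delta$ is the required subgroup.

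Let $T$ be a finite set of non-trivial absolute values of $K$. Their restrictions to $k(x,y,z)$ are non-trivial, because the extension is algebraic. By the approximation theorem there is $\epsilon\in k(x,y,z)^*$ with $|\epsilon|_v<1$ for all $v\in T$. Choose distinct $a,b\in k$ that are neither zeros nor poles of $\epsilon\in E(z)$. For $r\ge1$ put
$$t_r=\epsilon^{2r}\,\frac{z-a}{z-b}.\tag{4.5}$$
Then $\deg t_r=2r\deg\epsilon+1$, so $\delta(g(t_r))=1$ by (4.4). In particular, $\ker\delta$ has index 2.

As $r\to\infty$, we have $t_r\to0$ and $g(t_r)\to1$ at every $v\in T$. Thus any $f\notin\ker\delta$ is the limit, at all $v\in T$ at once, of the elements $f\,g(t_r)\in\ker\delta$. ⋄

If there are more than three variables, we can choose which ones to adjoin to $k$. Different choices give independent homomorphisms.

**Theorem 4.2.** *Let $K$ be an extension of odd degree of $k(x_1,\dots,x_n)$, where $n\ge4$. Then for every $m$ there is an epimorphism $G(K)\to(\mathbf Z/2)^m$ whose kernel is dense in the congruence topology.*

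Proof. We may assume that $n=4$. Put $K_0=k(x_1,\dots,x_4)$, and let $V$ be the $k$-linear span of $x_1,\dots,x_4$. Choose pairwise non-proportional vectors $\ell_1,\dots,\ell_m\in V\setminus\{0\}$. Let $\delta_\nu$ be the homomorphism of Theorem 3.2 for the extension $K/k(\ell_\nu)$, and put $\Delta=(\delta_1,\dots,\delta_m)$.

Fix a finite set $T$ of non-trivial absolute values of $K$, and choose $\epsilon\in K_0^*$ with $|\epsilon|_v<1$ for $v\in T$. Call $e\in(\mathbf Z/2)^m$ *small* if some sequence in $\Delta^{-1}(e)$ tends to $1$ at all $v\in T$. The small vectors form a subgroup. It suffices to prove that every vector is small.

Let $W\subset V$ be a hyperplane with basis $x,y,z$. Define $t_r$ and $g(t_r)$ by (4.1), (4.2) and (4.5), with distinct $a,b\in k$ to be chosen. There are two cases.

*Case 1:* $\ell_\nu\notin W$. Then $K_0=k(\ell_\nu)(x,y,z)$. If $a$ and $b$ avoid a finite subset of $k$, then $\delta_\nu(g(t_r))=1$ for all $r$, as in the previous proof.

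*Case 2:* $\ell_\nu\in W$. Then $\ell_\nu/z$ is a non-zero element of $k(x/z,y/z)$, so
$$k(\ell_\nu)(g(t_r))=k(\ell_\nu,\,x/z,\,y/z,\,t_r)=k(x,y,z,\epsilon^{2r}).\tag{4.6}$$
The degree of $K$ over this field is either infinite or divisible by $2r$. Hence $\delta_\nu(g(t_r))=0$, by Proposition 3.3.

We choose $a,b$ suitable for all $\nu$ in Case 1. Since $g(t_r)\to1$, the vector whose zero entries are exactly those with $\ell_\nu\in W$ is small. The field $k$ is infinite, so we can choose $W$ to contain none of the $\ell_\nu$, or to contain exactly one prescribed $\ell_\nu$. The differences of the resulting vectors include the standard basis of $(\mathbf Z/2)^m$. ⋄

Could one recover $\ker\delta$ by using infinitely many valuations at once? We show that the natural attempt fails.

Let $K=k(x,y,z)$. Let $\mathcal A$ be the set of all Krull valuations of $K$ that are trivial on $k$ and over whose residue field $G$ is anisotropic. Let $\mathcal H$ be the intersection of their valuation rings. Fix an embedding $G\subseteq SL(V)$ over $k$ and a basis of $V$. The valuation of a matrix means the least valuation of its entries.

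**Theorem 4.3.** *For every $h\in K^*$ there is $f\in G(K)$ with $\delta(f)=1$ such that*
$$v(f-1)\ge\max(0,v(h))\qquad\text{for all }v\in\mathcal A.\tag{4.7}$$
*Consequently, $\ker\delta$ does not contain the kernel of $G(\mathcal H)\to G(\mathcal H/I)$ for any non-zero ideal $I$.*

Proof. Let $\mathcal A'\supseteq\mathcal A$ be the set of valuations of $K$ that are trivial on $k$ and over whose residue field $D$ is a division algebra. For $v\in\mathcal A'$ and $u\in D\otimes K$, let $v(u)$ be the least valuation of a coordinate of $u$. The norm form is anisotropic over the residue field, so $v(N(u))=2v(u)$. Hence $v(uu')=v(u)+v(u')$.

For $v\in\mathcal A'$ we have
$$v\bigl(h/N(1+hi)\bigr)=v(h)-2\min(0,v(h))=|v(h)|.\tag{4.8}$$
Replacing $h$ by $h/N(1+hi)$, we may therefore assume that $v(h)\ge0$ on $\mathcal A'$. After translating $x,y,z$ by elements of $k$, we may also assume that $h$ is regular and non-zero at the origin. Put
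$$t=-\frac h{z\,N(w)},\qquad u=tw=h\,(zw)^{-1},\qquad f=g(t).\tag{4.9}$$

Let $v\in\mathcal A'$. The quaternion $u$ is pure, so $v(1-u)=\min(0,v(u))$. Since $f-1=2u(1-u)^{-1}$, we get
$$v(f-1)=\max\bigl(0,\ v(h)-v(zw)\bigr)\tag{4.10}$$
in $D\otimes K$. If $v(zw)\le0$, this is at least $v(h)$. If $v(zw)>0$, then $v(x),v(y),v(z)>0$, so $v(h)=0$ and the same inequality holds. The inclusion $S\to SL(V)$ is given by polynomials over $k$, so the inequality also holds for matrices. This proves (4.7).

It remains to find the parity of $\deg t$. A closed point $P\in\mathbf P^1_E$ of odd degree over $E$ gives a valuation $v_P\in\mathcal A'$, so $v_P(h)\ge0$. As $N(w)\in E^*$, such a point is not a pole of $t$ unless it is the point $z=0$. At that point $x,y,z$ all vanish and $h$ is a unit, so $t$ has a simple pole. Thus $\deg t$ is odd, and $\delta(f)=1$ by (4.4).

For the last claim, take $0\neq h\in I$. ⋄

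**Remark 4.4.** Another source of finite quotients of $G(K)$ is the group $G(K)/R$ of classes of $R$-equivalence, which can be non-trivial by [Pl]. The homomorphism $\delta$ does not factor through this group. Indeed, the rational curve $s\mapsto g(st)$ joins $1$ to $g(t)$.

## 5. Groups of every type.

We now exhibit groups satisfying the assumptions of Section 4. Let $\Phi$ be a reduced irreducible root system of rank $r$, with root lattice $Q$. Let $G_0$ be the split simply connected group of type $\Phi$, with split maximal torus $T_0$. Let $\theta$ be its Chevalley involution. It inverts $T_0$, and it maps $x_\alpha(s)$ to $x_{-\alpha}(-s)$ for each simple root $\alpha$.

Twisting $G_0$ by $\theta$ along $\mathbf Q(\sqrt{-1})/\mathbf Q$ gives the usual $\mathbf Q$-structure on the compact real form. Every extension of $\mathbf Q$ of odd degree embeds in $\mathbf R$. This proves our first statement.

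**Proposition 5.1.** *For every $\Phi$ there is a 2-anisotropic simply connected $\mathbf Q$-group of type $\Phi$ that splits over $\mathbf Q(\sqrt{-1})$.*

Over a field without orderings we use ramification instead. Let $k_0$ be any field of characteristic $\ne2$, and put $k=k_0(t_0,\dots,t_r)$.

The 2-torsion subgroup $\operatorname{Hom}(Q,\pm1)$ of the adjoint torus commutes with $\theta$. Together they generate a subgroup $A\simeq(\mathbf Z/2)^{r+1}$ of $\operatorname{Aut}G_0$. Identify $A$ with the Galois group of $k(\sqrt{t_0},\dots,\sqrt{t_r})/k$, in such a way that $\operatorname{Hom}(Q,\pm1)$ is the stabilizer of $\sqrt{t_0}$. Let $G$ be the corresponding twist of $G_0$.

**Proposition 5.2.** *This $k$-group $G$ is 2-anisotropic, and it splits over $k(\sqrt{t_0})$.*

Proof. Over $k(\sqrt{t_0})$ the twisting cocycle takes values in a split torus, so it is trivial by Hilbert's Theorem 90.

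Suppose that $G$ has a proper parabolic subgroup over an extension $L/k$ of odd degree. Give $k$ the lexicographic monomial valuation, with value group $\mathbf Z^{r+1}$. Some extension of it to $L$ has odd local degree, hence odd ramification index. For that extension, the values of $t_0,\dots,t_r$ are independent modulo 2. So $M=L(\sqrt{t_0},\dots,\sqrt{t_r})$ is a totally ramified extension of $L$ with Galois group $A$, and this group acts trivially on the residue field $\kappa$.

Our parabolic subgroup is an $M$-point of the variety of proper parabolic subgroups of $G_0$, fixed by the twisted Galois action. That variety is projective, so the point specializes to a $\kappa$-point. We obtain a proper parabolic subgroup $P\subset(G_0)_\kappa$ that is stable under $A$.

The determinant of the adjoint action of $P$ on $\mathfrak p=\operatorname{Lie}P$ is a non-trivial $A$-invariant character. It is a positive power of a primitive character $\chi$ of $P$, which is also $A$-invariant. The characters of $P$ form a saturated sublattice of the character lattice of a maximal torus, so $d\chi\ne0$. Hence $(\mathfrak p^*)^A\ne0$. The order of $A$ is invertible in $\kappa$, so $\mathfrak p^A\ne0$.

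On the other hand, no root lies in $2Q$, because every root belongs to some basis of $Q$. Hence the fixed space of $\operatorname{Hom}(Q,\pm1)$ in $\operatorname{Lie}G_0$ is $\operatorname{Lie}T_0$. The involution $\theta$ acts on this space by $-1$. Thus $(\operatorname{Lie}G_0)^A=0$, a contradiction. ⋄

Combining these propositions with Lemma 1.2 and Theorems 4.1 and 4.2, we obtain the answer to the question in the Introduction.

**Theorem 5.3.** *Let $\Phi$ be a reduced irreducible root system of rank $r$. Let $K$ be one of the following fields:*

*(a) $\mathbf Q(x_1,\dots,x_n)$, with $n\ge3$;*

*(b) $k_0(x_1,\dots,x_n)$, with $n\ge r+4$ and $k_0$ any field of characteristic $\ne2$.*

*Then there is an anisotropic simply connected $K$-group $G$ of type $\Phi$ such that $G(K)$ has a subgroup of index 2 that is dense in the congruence topology. This subgroup is not open for any finite set of height one valuations. If the inequality for $n$ is strict, then $G$ can be chosen so that $G(K)$ has dense normal subgroups of index $2^m$ for all $m$.*

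**Remark 5.4.** Here is a concrete instance. Let $G$ be any compact simply connected simple group over $\mathbf R$, and embed the unit quaternions in $G$ along a long root. By (4.4) with $t=z$, the element
$$(1+xi+yj+z\,ij)\,(1-xi-yj-z\,ij)^{-1}\tag{5.1}$$
is not a product of commutators and squares in $G(\mathbf R(x,y,z))$.

**Remark 5.5.** Our quotients are abelian, so they are consistent with the expectation that finite quotients of $G(K)$ are always solvable (cf [RSS]). We have not determined all dense subgroups of finite index. In particular, we do not know whether $\ker\delta$ is the only proper one in $G(\mathbf R(x,y,z))$ for compact $G$.

## References

[BD] J.-L. Brylinski, P. Deligne, Central extensions of reductive groups by $K_2$, Publ. Math. Inst. Hautes Études Sci. **94** (2001), 5–85.

[BG] K. S. Brown, S. M. Gersten, Algebraic K-theory as generalized sheaf cohomology, in: Algebraic K-theory I, Lecture Notes in Math. 341, Springer, 1973, 266–292.

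[EKLV] H. Esnault, B. Kahn, M. Levine, E. Viehweg, The Arason invariant and mod 2 algebraic cycles, J. Amer. Math. Soc. **11** (1998), 73–118.

[ERS] I. Efrat, A. S. Rapinchuk, Y. Segev, On graphs and valuations, preprint, 2016.

[Fu] W. Fulton, Intersection theory, second edition, Springer, 1998.

[Gi] H. Gillet, K-theory and intersection theory, in: Handbook of K-theory, Springer, 2005, 235–293.

[GMS] S. Garibaldi, A. Merkurjev, J.-P. Serre, Cohomological invariants in Galois cohomology, University Lecture Series 28, Amer. Math. Soc., 2003.

[Ke] G. R. Kempf, Instability in invariant theory, Ann. of Math. **108** (1978), 299–316.

[KM] N. Karpenko, A. Merkurjev, Motivic decomposition of compactifications of certain group varieties, J. Reine Angew. Math. **745** (2018), 41–58.

[Me] A. Merkurjev, Steenrod operations and degree formulas, J. Reine Angew. Math. **565** (2003), 13–26.

[Pa] I. Panin, Splitting principle and K-theory of simply connected semisimple algebraic groups, St. Petersburg Math. J. **10** (1999), 69–101.

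[Pl] V. P. Platonov, The Tannaka–Artin problem and reduced K-theory, Math. USSR Izv. **10** (1976), 211–243.

[PR] V. Platonov, A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.

[Qu] D. Quillen, Higher algebraic K-theory I, in: Algebraic K-theory I, Lecture Notes in Math. 341, Springer, 1973, 85–147.

[RS] A. S. Rapinchuk, Y. Segev, Valuation-like maps and the congruence subgroup property, Invent. Math. **144** (2001), 571–607.

[RSS] A. S. Rapinchuk, Y. Segev, G. M. Seitz, Finite quotients of the multiplicative group of a finite dimensional division algebra are solvable, J. Amer. Math. Soc. **15** (2002), 929–978.

[Se] Y. Segev, On finite homomorphic images of the multiplicative group of a division algebra, Ann. of Math. **149** (1999), 219–251.

[Sh] E. Shinder, On the motive of the group of units of a division algebra, J. K-Theory **13** (2014), 533–561.

[SS] Y. Segev, G. M. Seitz, Anisotropic groups of type $A_n$ and the commuting graph of finite simple groups, Pacific J. Math. **202** (2002), 125–225.

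[Sw] R. G. Swan, K-theory of quadric hypersurfaces, Ann. of Math. **122** (1985), 113–153.

[Vi] A. Vishik, Isotropic motives, J. Inst. Math. Jussieu **21** (2022), 1271–1330.
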